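\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\mathbf L}
\newcommand{\eps}{\varepsilon}
\newcommand{\GG}{\Gamma\backslash G}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thrm]{Definition}
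\newtheorem{ex}[thrm]{Example}
\newtheorem{rem}[thrm]{Remark}
\newtheorem{quest}[thrm]{Question}

\begin{document}

\title{Irreducible Lattices of Higher Rank Are Not Automatic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an irreducible cocompact lattice in a real semisimple Lie group of rank at least two is never automatic. The proof weighs normal forms by a polyhedral Finsler metric on the symmetric space, and turns an automatic structure into an invariant measure for the Weyl chamber flow which measure rigidity forbids.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A symmetric space $X=G/K$ of non-compact type and higher rank has many invariant Finsler metrics, and the polyhedral ones make it resemble a combinatorial object. Haettel, Schilling, Walsh and Wienhard \cite{HSWW} showed that their horofunction compactifications include all generalized Satake compactifications; the maximal one is treated in \cite{KL}. Haettel \cite{Hae} then found that, for most classical groups, one of these metrics is coarsely injective.

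Over non-Archimedean fields the resemblance is literal. Cocompact lattices act on Euclidean buildings and are biautomatic \cite{Swi}, and in most classical types this follows from the same polyhedral geometry \cite{Hae}. One would like to know whether real lattices have a finite combinatorial model too. The classical form of this question, which goes back to the beginnings of the theory \cite{ECHLPT, Farb}, asks whether they are automatic.

Recall that a group $\Gamma$ with a finite symmetric generating set $S$ is \emph{automatic} if there is a regular language $\cL\subset S^*$ mapping onto $\Gamma$ with the following property. Whenever two words of $\cL$ end at distance at most $1$ in the Cayley graph, their paths are uniformly close at all times. Biautomatic groups satisfy a two-sided version of this condition, and are in particular automatic.

In this article we answer the question negatively.

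\begin{thrm}\label{thm:main}
Let $G$ be a connected semisimple Lie group with finite center, without compact factors, and of real rank at least two. Then no irreducible cocompact lattice of $G$ is automatic.
\end{thrm}

\begin{cor}\label{cor:main}
\leavevmode
\begin{itemize}
\item[i)] There are closed Riemannian manifolds of non-positive curvature, already in dimension four, whose fundamental groups are not automatic. In particular, CAT(0) groups need not be automatic.
\item[ii)] Automaticity is not a quasi-isometry invariant.
\item[iii)] No lattice as in Theorem~\ref{thm:main} is a Helly group.
\item[iv)] A closed locally symmetric manifold of non-compact type has virtually biautomatic fundamental group if and only if it is finitely covered by a product of locally symmetric manifolds of rank one.
\end{itemize}
\end{cor}

\begin{rem}
Non-uniform irreducible lattices of higher rank are already known not to be automatic, because one of their filling functions is exponential. See \cite{ECHLPT} for $\mathrm{SL}(n,\ZZ)$ and Leuzinger--Young \cite{LY} in general. Thus no irreducible lattice of higher rank is automatic. Filling functions give no obstruction in the cocompact case, where the geodesics of $X$ provide a combing.

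The closest earlier results known to us concern biautomaticity. Leary and Minasyan \cite{LM} constructed CAT(0) groups which are not biautomatic, and Hughes and Valiunas \cite{HV} found such a group acting on the product of $\HH^2$ and a tree. These proofs rely on the two-sided structure and on the theory of rational subgroups \cite{GS}. To our knowledge, neither automaticity nor biautomaticity had been decided for any lattice in Theorem~\ref{thm:main}.
\end{rem}

To describe the proof, let $A<G$ be a maximal connected split torus, acting on $\GG$ from the right. A strongly connected component $\cC$ of the automaton of $\cL$ carries a Markov measure of maximal entropy. If the loops of $\cC$ are Zariski dense, a random bi-infinite path in $\cC$ follows a maximal flat of $X$. This produces a finite measure $\theta_\cC$ on $\GG$, defined in Subsection~\ref{subsec:measure}. A path has only one direction of time, so there is no evident reason for $\theta_\cC$ to be related to the whole of $A$. Our key result says that fellow travelling supplies the missing directions.

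\begin{thrm}\label{thm:key}
Let $\Gamma<G$ be an arithmetic lattice as in Subsection~\ref{subsec:structure}, and suppose that $\Gamma$ is automatic. Then the automaton has a component $\cC$, with Zariski dense loops, such that $\theta_\cC\le\nu$ for some finite $A$-invariant measure $\nu$ on $\GG$.
\end{thrm}

The measure $\theta_\cC$ has positive entropy, is singular with respect to Haar measure, and ignores proper arithmetic subspaces. Theorem~\ref{thm:key} therefore contradicts the classification of $A$-invariant measures by Einsiedler and Lindenstrauss \cite{EL}, which is the deepest result we quote. The component $\cC$ is found with the help of the Finsler metric whose horofunction compactification is the maximal Satake compactification.

Several steps adapt known ideas. Measures of maximal entropy and loop semigroups of automata were used to count in groups by Calegari--Fujiwara \cite{CF} and Gekhtman--Taylor--Tiozzo \cite{GTT}. Lemma~\ref{lem:saturation} is a growth gap argument in the manner of Dal'bo--Otal--Peign\'e \cite{DOP}. Lemma~\ref{lem:cover} is an elementary instance of the rigidity of top-dimensional flats \cite{KlL, EF}. The strict inequality in Proposition~\ref{prop:random} is analogous to the dimension gap of Morris--Sert \cite{MS}.

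In Section~\ref{sec:finsler} we collect geometric facts about $X$ and its Finsler metric. In Section~\ref{sec:automata} we study random paths in an automaton. In Section~\ref{sec:flats} we find large families of parallel normal forms and prove Theorem~\ref{thm:key}. In Section~\ref{sec:proof} we deduce Theorem~\ref{thm:main} and its corollary.

\section{Finsler geometry of the symmetric space}\label{sec:finsler}

\subsection{Structure theory}\label{subsec:structure}

Automaticity passes to quotients by finite normal subgroups, with the same language, and it is a commensurability invariant \cite[Thm.~4.1.4]{ECHLPT}. By the arithmeticity theorem and Godement's criterion \cite{Mar}, it suffices to prove Theorem~\ref{thm:main} in the following setting, which we keep until Subsection~\ref{subsec:consequences}.

The algebraic group $\bG$ is connected, adjoint, $\QQ$-simple, $\QQ$-anisotropic, and of real rank $r\ge2$. The group $G=\bG(\RR)^\circ$ is now allowed to have compact factors. The lattice $\Gamma<G\cap\bG(\QQ)$ is arithmetic and torsion-free, and it is cocompact.

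Fix a Cartan decomposition $\fg=\mathfrak k\oplus\fp$, a maximal abelian subspace $\fa\subset\fp$, and an open Weyl chamber $\fa^+$. We use the usual notation $K$, $A$, $M$, $N$, $P=MAN$, $W$ and $\rho$, and write $\fn$, $\bar\fn$ for the sums of the positive and of the negative root spaces. Let $X=G/K$, with base point $p_0$ and Riemannian distance $d$. Let $\kappa:G\to\overline{\fa^+}$ be the Cartan projection, and put
\[
|g|=d(p_0,gp_0),\qquad B_R=\{g\in G:|g|\le R\}.
\]
Fix $R_0$ such that $\Gamma p_0$ is $R_0$-dense in $X$. Haar measure on $G$ and on $\GG$ is written $\vol$, and is normalized so that $\vol(\GG)=1$. Unnumbered constants $c,C>0$ may change from line to line.

\subsection{Horofunctions and shadows}

Put
\[
\delta(g)=2\rho(\kappa(g)).
\]
Let $\tau$ be the irreducible representation of $G$ generated by the line $\Lambda^{\dim\fn}\fn$ in $\Lambda^{\dim\fn}\fg$. For the natural $K$-invariant Euclidean norm we have $\|\tau(g)\|=e^{\delta(g)}$. Hence
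\begin{equation}\label{eq:triangle}
\delta(gg')\le\delta(g)+\delta(g').
\end{equation}
Also $\delta(g^{-1})=\delta(g)\le C|g|$. The function $(gp_0,g'p_0)\mapsto\delta(g^{-1}g')$ is the polyhedral Finsler distance whose dual unit ball in $\fa^*$ is the convex hull of $W\cdot2\rho$. By \cite{KL, HSWW}, its horofunction compactification is the maximal Satake compactification.

We need only the horofunctions in the closed orbit $G/P$. For $\xi=kP$ with $k\in K$, such a horofunction is given by
\[
b_\xi(kne^Hp_0)=-2\rho(H)\qquad(n\in N,\ H\in\fa).
\]
These functions are uniformly Lipschitz, and $e^{-b_\xi}$ is the Poisson kernel. Thus $\int_{G/P}e^{-b_\xi(x)}d\xi=1$ for all $x\in X$, where $d\xi$ is the $K$-invariant probability measure.

\begin{lem}[Shadow Lemma]\label{lem:shadow}
For every $R>0$ there is $C_R$ such that, for all $y\in G$,
\[
\vol\{g\in B_R: d(yp_0,gAp_0)\le R\}\le C_R\,e^{-\delta(y)}.
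\]
\end{lem}

\begin{proof}
Since $B_R$ is right $K$-invariant, it suffices to treat the chamber $g\exp(\overline{\fa^+})p_0$ in place of the flat $gAp_0$. Suppose that $g\in B_R$ and $d(yp_0,ge^Hp_0)\le R$ with $H\in\overline{\fa^+}$, and let $\xi=gP$. Then $b_\xi(ge^Hp_0)=b_\xi(gp_0)-2\rho(H)$ and $|2\rho(H)-\delta(y)|\le CR$. Therefore $e^{-b_\xi(yp_0)}\ge e^{\delta(y)-CR}$. By Markov's inequality, such $\xi$ form a set of measure at most $e^{CR-\delta(y)}$. Finally, the image of $\vol|_{B_R}$ under $g\mapsto gP$ is $K$-invariant, hence a multiple of $d\xi$.
\end{proof}

In Cartan coordinates the density of Haar measure is at most $Ce^{2\rho(H)}$. Comparing a sum over $\Gamma$ with an integral gives
\begin{equation}\label{eq:count}
\sum_{\gamma\in\Gamma\cap B_t}e^{-\delta(\gamma)}\le C(1+t)^r.
\end{equation}

\subsection{Proper subgroups}

\begin{lem}\label{lem:subgroups}
Let $\bL$ be a proper $\QQ$-subgroup of $\bG$, and let $L=\bL(\RR)\cap G$.
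\begin{itemize}
\item[i)] The series $\sum_{\gamma\in\Gamma\cap L}e^{-\delta(\gamma)}$ converges.
\item[ii)] The set $\{gP: g\in G,\ gAg^{-1}\subset L\}$ lies in a proper subvariety of $G/P$.
\end{itemize}
\end{lem}

\begin{proof}
The group $\bL^\circ$ is reductive because $\bG$ is anisotropic. The largest ideal of $\fg$ contained in the Lie algebra $\fl$ of $L$ is defined over $\QQ$, so it is zero. As $L$ has finitely many components, we may replace it by $L^\circ$.

i) It suffices to show that $\int_Le^{-\delta}<\infty$. Conjugating $L$ changes $\delta$ by a bounded amount, so by \cite{Mos} we may assume that $\fl$ is stable under the Cartan involution. Let $\fa_L$ be a maximal abelian subspace of $\fl\cap\fp$. For $Y\in\fa_L$, the number $\delta(e^Y)$ is the sum of the positive eigenvalues of $\ad Y$ on $\fg=\fl\oplus\fl^\perp$. Integration in the Cartan coordinates of $L$ gives
\[
\int_Le^{-\delta}\le C\int_{\fa_L}e^{-\beta(Y)}\,dY,
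\]
where $\beta(Y)$ is the sum of the positive eigenvalues of $\ad Y$ on $\fl^\perp$. The eigenvalues on $\fl^\perp$ are symmetric about $0$, so $\beta(Y)=0$ implies that $Y$ centralizes $\fl^\perp$. The centralizer of $\fl^\perp$ in $\fl$ is an ideal of $\fg$, so then $Y=0$. By homogeneity $\beta(Y)\ge c|Y|$, and the integral converges.

ii) The subgroups $gAg^{-1}\subset L$ are maximal connected split tori of $L$, so they are conjugate in $L$. The set in question is therefore a finite union of orbits $LgP$ with $gAg^{-1}\subset L$. Such an orbit has dimension $\dim(\fl\cap\Ad(g)\bar\fn)$. If this were $\dim\bar\fn$, the reductive algebra $\fl$ would contain both $\Ad(g)\bar\fn$ and $\Ad(g)\fn$. These generate a non-zero ideal of $\fg$, which is impossible.
\end{proof}

\subsection{Projection to a maximal flat}

We write $\pi_F$ for the nearest point projection to a maximal flat $F$. It is $1$-Lipschitz, and far from $F$ it collapses at least one direction.

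\begin{lem}\label{lem:projection}
For all $s,\eps>0$ there is $R$ with the following property. If $F$ is a maximal flat and $d(x,F)>R$, then $\pi_F(B(x,s))$ lies within distance $\eps$ of an affine hyperplane of $F$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $x_n$ with $d(x_n,F)\to\infty$. We may assume that $F=Ap_0$, that $\pi_F(x_n)=p_0$, and that the directions of the segments $[p_0,x_n]$ converge to a unit vector $Y\in\fp$ orthogonal to $\fa$. By maximality of $\fa$, the centralizer of $Y$ in $\fa$ lies in a hyperplane. Choose $y_n\in B(x_n,s)$ such that $\pi_F(y_n)=e^{H_n}p_0$ with $H_n$ at distance at least $\eps$ from this hyperplane.

Along a subsequence, $H_n\to H$, and the segments $[p_0,x_n]$ and $[e^{H_n}p_0,y_n]$ converge to two asymptotic rays. Both rays are orthogonal to $[p_0,e^Hp_0]$, so they bound a flat half-strip \cite[II.9.3]{BH}. Hence $[Y,H]=0$, a contradiction.
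\end{proof}

\section{Automatic structures and random paths}\label{sec:automata}

From now on we assume, for a contradiction, that $\Gamma$ is automatic.

\subsection{Normal forms}

We may assume that every $x\in\Gamma$ has exactly one representative in $\cL$, its \emph{normal form} \cite[Thm.~2.5.1]{ECHLPT}. The normal forms of adjacent elements then have lengths differing by a bounded amount \cite[Lemma~2.3.9]{ECHLPT}. Let $\cA$ be a deterministic automaton for $\cL$ in which every state lies on an accepting path, and let $Q$ be its set of states.

For $n\ge0$, delete the last $n$ letters of the normal form of $x$, or all letters if there are fewer. Let $T_nx\in\Gamma$ be the value of the remaining word, and let $q_n(x)\in Q$ be the state it leads to. The word metric on $\Gamma$ is bi-Lipschitz to $d(x,y):=d(xp_0,yp_0)$. So fellow travelling and the bound on length differences give a constant $C_1$ with
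\begin{equation}\label{eq:lip}
d(T_nx,T_ny)\le C_1\,d(x,y),\qquad d(T_nx,x)\le C_1n
\end{equation}
for all $x,y\in\Gamma$ and all $n$.

\subsection{Divergent components}

A \emph{labelled graph} is a finite directed graph, possibly with multiple edges, whose edges are labelled by elements of $\Gamma$. A directed path $w$ has a length $\ell(w)$ and a label $\bar w\in\Gamma$, the product of its edge labels. A \emph{loop} is a closed directed path, not necessarily simple. \emph{Component} means strongly connected component.

\begin{defi}
A labelled graph is \emph{unambiguous} if each path is determined by its initial vertex, its terminal vertex and its label. A set $\Lambda$ of loops at a vertex $q$ is \emph{divergent} if
\[
\sum_{w\in\Lambda}e^{-\delta(\bar w)}=\infty.
\]
If such a set exists, we also call $q$ and its component divergent.
\end{defi}

The automaton $\cA$ is unambiguous, by uniqueness of normal forms. In an unambiguous graph the loops at a vertex have distinct labels, so \eqref{eq:count} gives
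\begin{equation}\label{eq:loops}
\sum_{w\text{ loop at }q,\ \ell(w)\le n}e^{-\delta(\bar w)}\le C(1+n)^r.
\end{equation}

\begin{lem}\label{lem:saturation}
Let $\Lambda$ be a divergent set of loops at a vertex $q$ of an unambiguous graph. Then every path in the component of $q$ is a subpath of some element of $\Lambda$.
\end{lem}

\begin{proof}
Suppose that the path $u$ occurs in no element of $\Lambda$. Extending it, we may assume that $u$ is a loop at $q$ of positive length. Choose a finite set $\Lambda_0\subset\Lambda$ with
\[
\sum_{w\in\Lambda_0}e^{-\delta(\bar w)}\ge2\,\ell(u)\,e^{\delta(\bar u)},
\]
and consider the loops $w_1uw_2u\cdots w_ju$ with all $w_i\in\Lambda_0$.

A given loop has at most $\ell(u)^j$ such decompositions. Indeed, suppose that we know where $w_i$ starts, and take the first occurrence of $u$ from that position on. It starts no later than the end of $w_i$, and it is not contained in $w_i$. This leaves at most $\ell(u)$ possibilities for the end of $w_i$.

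By \eqref{eq:triangle}, the sum of $e^{-\delta}$ over the labels of these loops is therefore at least $2^j$. Their lengths are at most $Cj$, which contradicts \eqref{eq:loops} for large $j$.
\end{proof}

\subsection{Random paths}

Let $\cC$ be a component containing an edge, and let $e^{h}$, with $h=h_\cC$, be the spectral radius of its adjacency matrix. The space $\Sigma_\cC$ of bi-infinite paths carries the \emph{Parry measure} $\PP_\cC$ \cite{Par}. This is an ergodic stationary Markov chain, in which a path $w$ from $q$ to $q'$ has probability
\begin{equation}\label{eq:parry}
\PP_\cC[w]=a_q\,a'_{q'}\,e^{-h\ell(w)},
\end{equation}
where $a$ and $a'$ are positive left and right eigenvectors. In particular the number of paths of length $n$ is comparable to $e^{hn}$.

A path $\sigma=(e_t)_{t\in\ZZ}\in\Sigma_\cC$ defines a sequence in $\Gamma$ by $\gamma_0(\sigma)=e$ and $\gamma_{t+1}(\sigma)=\gamma_t(\sigma)\bar e_t$.

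We will use the central limit theorem of Benoist and Quint \cite[Thm.~1.1]{BQclt}. Consider independent identically distributed $g_i\in\mathrm{GL}(d,\RR)$ with a finite second moment. Suppose that the semigroup generated by the support is strongly irreducible and has unbounded image in $\mathrm{PGL}(d,\RR)$. If $\lambda_1$ is the top Lyapunov exponent, then $(\log\|g_1\cdots g_j\|-j\lambda_1)/\sqrt j$ converges in law to a centered Gaussian of \emph{positive} variance.

\begin{prop}\label{prop:random}
Let $\cC$ be a divergent component of an unambiguous graph. Then the labels of the loops at a divergent vertex are Zariski dense in $\bG$. Moreover there are $\lambda\in\fa^+$ and a measurable map $g:\Sigma_\cC\to G$ such that:
\begin{itemize}
\item[i)] almost surely, $d(\gamma_t(\sigma)p_0,\,g(\sigma)e^{t\lambda}p_0)=o(|t|)$ as $t\to\pm\infty$;
\item[ii)] the law of $g(\sigma)P$ gives measure zero to proper subvarieties of $G/P$;
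\item[iii)] $0<h_\cC<2\rho(\lambda)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $q$ be a divergent vertex. The labels of the loops at $q$ are distinct and form a semigroup. Its Zariski closure is a $\QQ$-subgroup, which must be $\bG$ by Lemma~\ref{lem:subgroups}~i). In particular $\cC$ is not a single cycle, so $h>0$.

Start the chain at $q$ and cut it at its returns to $q$. This gives independent identically distributed loops $w_1,w_2,\dots$. Their length has an exponential moment; let $\bar\ell$ be its mean. The law $\mu$ of $\bar w_1$ generates a Zariski dense semigroup.

i) With $\lambda\in\overline{\fa^+}$, this is the geometric form of the two-sided Oseledets theorem; see \cite{Kai}. The Lyapunov vector of $\mu$ is $\bar\ell\lambda$. It lies in the open chamber by Zariski density \cite{GM}, \cite[Thm.~10.9]{BQ}.

ii) The flag $g(\sigma)P$ is determined by the future of $\sigma$. Its law is a mixture of translates of its law for the chain started at $q$, and the latter is $\mu$-stationary. So it suffices to apply the usual argument to a stationary measure. Suppose that some proper irreducible subvariety has positive measure. Take those of minimal dimension, and among them those of maximal measure. They form a finite set, which by stationarity is permuted by the support of $\mu$. By Zariski density each of them is invariant under $\bG$, which is absurd.

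iii) Write $w^{(j)}=w_1\cdots w_j$. The matrices $e^{-h\ell(w_i)}\tau(\bar w_i)$ satisfy the hypotheses of the central limit theorem, by Zariski density. The logarithm of the norm of the product of the first $j$ of them is
\[
Y_j=\delta(\bar w^{(j)})-h\,\ell(w^{(j)}),
\]
and the top exponent is $\bar\ell\,(2\rho(\lambda)-h)$. Suppose that $h\ge2\rho(\lambda)$. Then, for large $j$, with probability at least $c>0$ we have both $Y_j\le-\sqrt j$ and $\ell(w^{(j)})\le2\bar\ell j$. On the other hand, by \eqref{eq:parry}, each possible value $w$ of $w^{(j)}$ has probability $e^{-h\ell(w)}$. Using \eqref{eq:loops} we obtain
\[
c\,e^{\sqrt j}\le\mathbb E\big[e^{-Y_j};\ \ell(w^{(j)})\le2\bar\ell j\big]\le\sum_{\ell(w)\le2\bar\ell j}e^{-\delta(\bar w)}\le Cj^r,
\]
a contradiction.
\end{proof}

\begin{rem}\label{rem:unique}
Two geodesic lines of $X$ at sublinear distance from each other are parallel. Since $\lambda$ is regular, property i) therefore determines $\lambda$ and the coset $g(\sigma)MA$. These do not change if the points $\gamma_t(\sigma)p_0$ are moved by a bounded amount. We always choose $g(\sigma)$ in its coset so that $g(\sigma)p_0$ is the projection of $p_0$ to the flat $g(\sigma)Ap_0$.
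\end{rem}

\section{Parallel normal forms along flats}\label{sec:flats}

We now show that a divergent family of paths can be accompanied by about $D^r$ other paths within distance about $D$, for every $D$. This is enough to fill a definite proportion of a ball in a flat.

\subsection{Covering a flat}

Identify $\fa$ isometrically with $\RR^r$, and put $I_t=[-t,t]^r$. Given $g\in G$, identify the flat $F=gAp_0$ with $\RR^r$ by $H\mapsto ge^Hp_0$. For each $v\in\ZZ^r$ choose $x_v\in\Gamma$ with $d(x_vp_0,ge^vp_0)\le R_0$. By \eqref{eq:lip} there is a constant $C_2$, independent of $g$ and $n$, such that
\begin{equation}\label{eq:lip2}
d(T_nx_v,T_nx_{v'})\le C_2\|v-v'\|_\infty.
\end{equation}

\begin{lem}\label{lem:cover}
There are constants $c_1,R_1>0$ with the following property. For all $g\in G$, all $n\ge0$, and all integers $t\ge C_1n+R_0+C_2+\sqrt r$, there is a set $E\subset\ZZ^r\cap I_{2t}$ with $\#E\ge c_1t^r$ such that the points $(T_nx_v)p_0$, $v\in E$, are pairwise distinct and lie within $R_1$ of $F$.
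\end{lem}

\begin{proof}
Put $f(v)=(T_nx_v)p_0$. Extend $\pi_F\circ f$ piecewise linearly, over a triangulation of the unit cubes with integer vertices, to a map $\Phi:\RR^r\to\RR^r$. By \eqref{eq:lip} and \eqref{eq:lip2}, the map $\Phi$ moves points by at most $t$. Brouwer's theorem then gives $\Phi(I_{2t})\supset I_t$.

The image of the cube $v+[0,1]^r$ lies in the convex hull of $\pi_F(\overline{B}(f(v),C_2))$. By Lemma~\ref{lem:projection} we can choose $R_1$, depending only on $X$ and $C_2$, so that this convex hull has volume at most $5^{-r}$ whenever $d(f(v),F)>R_1$. There are at most $(5t)^r$ integer points in $I_{2t}$. So the cubes with $d(f(v),F)>R_1$ cover a part of $I_t$ of volume at most $t^r$, and the remaining cubes cover volume at least $t^r$.

All cubes with the same value $f(v)$ are mapped into one ball of radius $C_2$. Hence the remaining cubes account for at least $(2C_2)^{-r}t^r$ distinct values. Choose one $v$ for each value.
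\end{proof}

\subsection{The graph of parallel paths}

For an integer $D\ge1$ put
\[
k=k(D)=\lceil c_2D^r\rceil,\qquad\text{where } c_2=\frac{c_1}{2\cdot7^r}.
\]

\begin{defi}
The vertices of the labelled graph $\cA_D$ are the $k$-tuples of \emph{pairwise distinct} pairs $(z_i,q_i)\in\Gamma\times Q$ with $z_1=e$ and $|z_i|\le C_2D$. An edge from $(z_i,q_i)_i$ to $(z_i',q_i')_i$ is a $k$-tuple of edges of $\cA$, the $i$-th going from $q_i$ to $q'_i$ with label $s_i$, such that $z_i'=s_1^{-1}z_is_i$ for all $i$. The label of this edge is $s_1$.
\end{defi}

A path in $\cA_D$ from $(z_i,q_i)_i$ to $(z'_i,q'_i)_i$ thus consists of $k$ paths $w_1,\dots,w_k$ in $\cA$ which satisfy
\begin{equation}\label{eq:parallel}
z_i\bar w_i=\bar w_1z_i'.
\end{equation}
Since $\cA$ is unambiguous, the path is determined by its endpoints and any one of the labels $\bar w_i$. In particular $\cA_D$ is unambiguous.

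\begin{prop}\label{prop:divergent}
For every $D$, the graph $\cA_D$ has a divergent vertex.
\end{prop}

\begin{proof}
Let $N_D$ be the number of vertices of $\cA_D$, and fix an integer $J\ge4\cdot5^rN_D/c_1$. Let $n\ge1$, and choose an integer $t\ge D$ so large that Lemma~\ref{lem:cover} applies to $T_{n},T_{2n},\dots,T_{Jn}$.

Consider any point $\Gamma g\in\GG$. Choose the representative $g$ so far away that the normal forms of all $x_v$ with $v\in I_{2t}$ have length at least $Jn$. For $1\le j\le J$, let $E_j$ be the set given by Lemma~\ref{lem:cover} for $T_{jn}$.

\medskip
\emph{Step 1: many points belong to many of these sets.} Partition $\ZZ^r$ into cubes of side $D$. At most $(7t/D)^r$ of them meet $I_{2t}$. Let $E_j'\subset E_j$ consist of the points whose cube contains at least $k$ points of $E_j$. We have discarded at most $c_2D^r(7t/D)^r=c_1t^r/2$ points, so $\#E_j'\ge c_1t^r/2$.

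Call $v$ \emph{good} if it lies in more than $N_D$ of the sets $E_j'$. The points which are not good contribute at most $N_D(5t)^r\le Jc_1t^r/4$ to $\sum_j\#E_j'$. Each good point contributes at most $J$. Hence there are at least $c_1t^r/4$ good points.

\medskip
\emph{Step 2: each good point gives a loop with both ends near $F$.} Let $v$ be good, and let $j^*$ be the largest index with $v\in E'_{j^*}$. Choose distinct points $v_1=v,v_2,\dots,v_k$ of $E_{j^*}$ in the cube of $v$, and put $y_i=x_{v_i}$. For $0\le m\le j^*n$ consider
\[
\mathbf z_m=\big((T_my_1)^{-1}T_my_i,\ q_m(y_i)\big)_{1\le i\le k}.
\]
The $k$ pairs in $\mathbf z_m$ are distinct. Otherwise, by unambiguity, two of the truncated normal forms would coincide. Two of the elements $T_{j^*n}y_i$ would then be equal, contrary to the choice of $E_{j^*}$. Together with \eqref{eq:lip2}, this shows that $\mathbf z_m$ is a vertex of $\cA_D$. The normal forms of the $y_i$ define an edge from $\mathbf z_{m+1}$ to $\mathbf z_m$.

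Since $v$ is good, there are indices $j'<j$ with $v\in E_{j'}\cap E_j$, $j\le j^*$ and $\mathbf z_{jn}=\mathbf z_{j'n}$. So there is a loop $w$ in $\cA_D$ of length at least $n$ such that, with $\gamma=T_{jn}x_v$, both points
\[
\gamma p_0\qquad\text{and}\qquad\gamma\bar wp_0=(T_{j'n}x_v)p_0
\]
lie within $R_1$ of $F$.

Some value of $j$ occurs for at least $c_1t^r/(4J)$ good points. These points belong to $E_j$, so the corresponding elements $\gamma$ are distinct. The projections $\pi_F(\gamma p_0)$ lie in $I_{3t}$.

\medskip
\emph{Step 3: averaging over flats.} Let $\mathcal U_n\subset\GG$ be the image of
\[
\bigcup_w\ \{g'\in B_{R_1+1}: d(\bar wp_0,g'Ap_0)\le R_1\},
\]
where $w$ runs over the loops of $\cA_D$ of length at least $n$. Take $\gamma$ as in Step 2 and $H$ within distance $1$ of $\pi_F(\gamma p_0)$. Then $g'=\gamma^{-1}ge^H$ shows that $\Gamma ge^H\in\mathcal U_n$. These unit balls overlap with bounded multiplicity, because $\Gamma p_0$ is uniformly discrete. Hence
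\[
\mathrm{Leb}\{H\in I_{4t}:\Gamma ge^H\in\mathcal U_n\}\ge c\,t^r/J,
\]
where $c$ does not depend on $g$ or $n$. Integrating over $\Gamma g$, and using that $\vol$ is $A$-invariant, we get $\vol(\mathcal U_n)\ge c/J$. By the Shadow Lemma,
\[
\sum_{w\text{ loop in }\cA_D,\ \ell(w)\ge n}e^{-\delta(\bar w)}\ge c/J
\]
for every $n$. The tails of this series do not tend to zero, so it diverges. As there are finitely many vertices, one of them is divergent.
\end{proof}

Let $\cD$ be a divergent component of $\cA_D$. For each $i$, the $i$-th coordinates of the paths of $\cD$ lie in a single component $\cC_i$ of $\cA$. This gives a map $\Sigma_\cD\to\Sigma_{\cC_i}$, which we write $\sigma\mapsto\sigma_i$. The next lemma will make our estimates independent of $D$.

\begin{lem}\label{lem:marginals}
Each $\cC_i$ is divergent, and the image of $\PP_\cD$ under $\sigma\mapsto\sigma_i$ is $\PP_{\cC_i}$.
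\end{lem}

\begin{proof}
Let $(z_i,q_i)_i$ be a divergent vertex of $\cD$. By \eqref{eq:parallel}, distinct loops at this vertex project to distinct loops at $q_i$, and their labels are conjugated by $z_i$. This changes $\delta$ by a bounded amount, so the projected loops form a divergent set.

By Lemma~\ref{lem:saturation}, every path in $\cC_i$ is therefore the projection of a path in $\cD$. It has at most $N_D^2$ lifts, since a lift is determined by its endpoints. Counting paths gives $h_\cD=h_{\cC_i}$. By \eqref{eq:parry}, the image of $\PP_\cD$ is then bounded by a multiple of $\PP_{\cC_i}$. Both are shift-invariant probability measures and $\PP_{\cC_i}$ is ergodic, so they are equal.
\end{proof}

\subsection{The invariant measure}\label{subsec:measure}

Fix $R_2$ so large that, for each of the finitely many divergent components $\cC$ of $\cA$, the set
\[
\Sigma'_\cC=\{\sigma\in\Sigma_\cC:|g(\sigma)|\le R_2\}
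\]
has $\PP_\cC$-measure at least $1/2$. For $s>0$, let $\beta_s$ be the measure on $MA$ which is the product of the Haar probability on $M$ and Lebesgue measure on the ball of radius $s$ in $\fa$.

\begin{defi}
For a divergent component $\cC$ of $\cA$, let $\theta_\cC$ be the image of $\PP_\cC|_{\Sigma'_\cC}\otimes\beta_1$ under the map $(\sigma,b)\mapsto\Gamma g(\sigma)b$. It is a non-zero finite measure on $\GG$.
\end{defi}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Fix $D$, and let $\cD$ be a divergent component of $\cA_D$, given by Proposition~\ref{prop:divergent}. Let $\tilde\nu_D$ be the image of $\PP_\cD\otimes\beta_{C_2D+1}$ under $(\sigma,b)\mapsto\Gamma g(\sigma_1)b$. Its mass is at most $CD^r$.

Take a typical $\sigma\in\Sigma_\cD$, and let $(z_i,q_i)_i$ be its vertex at time $0$. By \eqref{eq:parallel}, the points $z_i\gamma_t(\sigma_i)p_0$ and $\gamma_t(\sigma_1)p_0$ stay at bounded distance for all $t\in\ZZ$. By Remark~\ref{rem:unique},
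\[
z_i\,g(\sigma_i)=g(\sigma_1)\,m_ie^{H_i}\qquad\text{with }m_i\in M,\ H_i\in\fa.
\]
Here $g(\sigma_1)e^{H_i}p_0$ is the projection of $z_ip_0$ to the flat $g(\sigma_1)Ap_0$, while $g(\sigma_1)p_0$ is the projection of $p_0$. Hence $|H_i|\le|z_i|\le C_2D$.

If $\sigma_i\in\Sigma'_{\cC_i}$, then $z_ip_0$ lies within $R_2$ of $g(\sigma_1)e^{H_i}p_0$. Since the pairs $(z_i,q_i)$ are distinct, the unit balls about these $H_i$ overlap with multiplicity at most a constant $C_3$, which is independent of $D$. By Lemma~\ref{lem:marginals}, we may compute $\theta_{\cC_i}$ by integrating over $\sigma\in\Sigma_\cD$. As $\Gamma g(\sigma_i)=\Gamma g(\sigma_1)m_ie^{H_i}$, we obtain
\[
\sum_{i=1}^k\theta_{\cC_i}\le C_3\,\tilde\nu_D.
\]
Some component $\cC$ occurs at least $k/\#Q$ times among the $\cC_i$. For this component,
\[
\theta_\cC\le\nu_D:=\frac{C_3\,\#Q}{k}\,\tilde\nu_D.
\]

Because $k\ge c_2D^r$, the masses of the $\nu_D$ are bounded. Balls in $\fa$ form a F\o lner sequence, so for each $a\in A$ the measure $\nu_D$ differs from its translate by $a$ by $O(1/D)$ in total variation. Let $D\to\infty$ along a subsequence on which $\cC$ is constant and $\nu_D$ converges weakly on the compact space $\GG$. The limit $\nu$ is $A$-invariant and satisfies $\theta_\cC\le\nu$. The loops of $\cC$ are Zariski dense by Proposition~\ref{prop:random}.
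\end{proof}

\section{Non-automaticity of lattices}\label{sec:proof}

\subsection{Measure rigidity}

Let $\mathcal V\subset\GG$ be the set of points $\Gamma g$ such that $gAg^{-1}\subset\bL(\RR)$ for some proper $\QQ$-subgroup $\bL$ of $\bG$. We use the following consequence of the classification in \cite{EL}.

\begin{thrm}[\cite{EL}, Thm.~1.1]\label{thm:EL}
Let $\nu$ be an $A$-invariant ergodic probability measure on $\GG$. Then at least one of the following holds:
\begin{itemize}
\item[i)] $\nu$ is absolutely continuous with respect to $\vol$;
\item[ii)] $\nu(\mathcal V)=1$;
\item[iii)] every element of $A$ has zero entropy for $\nu$.
\end{itemize}
\end{thrm}

Indeed, the theorem of \cite{EL} places the measure on an orbit $\Gamma\bL(\RR)g$ of a reductive $\QQ$-subgroup with $gAg^{-1}\subset\bL(\RR)$. It writes $\bL$ as an almost direct product of a torus and three semisimple $\QQ$-groups. On the first of these the measure is Haar up to finite index, on the second it has zero entropy, and the third is a product of groups of rank one. If $\bL\ne\bG$, we are in case ii). If $\bL=\bG$, then $\QQ$-simplicity leaves a single factor, and $r\ge2$ excludes the third type. Averaging $\nu$ over the finitely many components of the split torus, in order to apply \cite{EL}, does not affect these alternatives.

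We now check that $\theta_\cC$ is incompatible with each of the three cases.

\begin{prop}\label{prop:singular}
Let $\cC$ be a divergent component of $\cA$, with Lyapunov vector $\lambda$, and put $a=e^\lambda$ and $\theta=\theta_\cC$.
\begin{itemize}
\item[i)] The measure $\theta$ is singular with respect to $\vol$.
\item[ii)] We have $\theta(\mathcal V)=0$.
\item[iii)] No finite $a$-invariant measure $\nu'\ge\theta$ has zero entropy for $a$.
\end{itemize}
\end{prop}

\begin{proof}
Write $h=h_\cC$. For a small $\eps>0$, let
\[
\Sigma_n=\{\sigma\in\Sigma'_\cC: d(\gamma_n(\sigma)p_0,\,g(\sigma)a^np_0)\le\eps n\}.
\]
By Proposition~\ref{prop:random}, $\PP_\cC(\Sigma'_\cC\setminus\Sigma_n)\to0$. Below, $b$ denotes an element of the support of $\beta_1$. It commutes with $a$ and satisfies $|b|\le1$. The constants in the exponents do not depend on $\eps$ or $n$.

\medskip
i) Let $\sigma\in\Sigma_n$ and $g=g(\sigma)b$, so that $g\in B_{R_2+1}$. Choose $y\in\Gamma$ with $d(yp_0,ga^np_0)\le R_0$. Then
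\[
\delta(y)\ge2n\rho(\lambda)-C,\qquad d(y,\gamma_n(\sigma))\le\eps n+C.
\]
There are at most $Ce^{hn}$ values of $\gamma_n(\sigma)$, hence at most $Ce^{(h+C\eps)n}$ values of $y$. By the Shadow Lemma, all these points $\Gamma g$ lie in a set of Haar measure at most
\[
Ce^{(h+C\eps-2\rho(\lambda))n}.
\]
Since $h<2\rho(\lambda)$, this tends to $0$ when $\eps$ is small. The $\theta$-measure of the complement of this set also tends to $0$. So $\theta$ is singular.

\medskip
ii) If $\Gamma g(\sigma)b\in\mathcal V$, then $g(\sigma)Ag(\sigma)^{-1}$ lies in one of the countably many proper $\QQ$-subgroups. By Lemma~\ref{lem:subgroups}~ii) and Proposition~\ref{prop:random}~ii), this has probability zero.

\medskip
iii) Choose a neighborhood $\mathcal O\subset B_1$ of $e$ so small that $u\mapsto xu$ is injective on $\mathcal O\cup a^{-1}\mathcal Oa$ for every $x\in\GG$. Choose a finite Borel partition $\mathcal P$ of $\GG$ such that $x'\in x\mathcal O$ whenever $x$ and $x'$ lie in the same atom. Put $\mathcal P_n=\bigvee_{j=0}^n\mathcal Pa^{-j}$. By induction on $j$, two points in the same atom of $\mathcal P_n$ satisfy $x'=xu$, where $a^{-j}ua^j\in\mathcal O$ for all $0\le j\le n$.

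Suppose that $\sigma,\sigma'\in\Sigma_n$ and that $\Gamma g(\sigma)b$ and $\Gamma g(\sigma')b'$ lie in the same atom of $\mathcal P_n$. Then $\gamma g(\sigma')b'=g(\sigma)bu$ for some $\gamma\in\Gamma$ and some $u$ as above. It follows that
\[
|\gamma|\le2R_2+3,\qquad d\big(\gamma\,\gamma_n(\sigma'),\,\gamma_n(\sigma)\big)\le2\eps n+3.
\]
Given $\sigma$, there are thus at most $Ce^{C\eps n}$ possibilities for $\gamma_n(\sigma')$. By unambiguity, a bound of the same form holds for the first $n$ edges of $\sigma'$. By \eqref{eq:parry}, the paths of $\Sigma_n$ contribute at most $Ce^{(C\eps-h)n}$ to the $\theta$-measure of any one atom.

Now suppose that $\nu'\ge\theta$ has zero entropy. Then the entropy of $\mathcal P_n$ is $o(n)$. By Markov's inequality, the atoms of $\nu'$-measure less than $e^{-\eps n}$ have total $\nu'$-measure $o(1)$, hence total $\theta$-measure $o(1)$. There are at most $Ce^{\eps n}$ other atoms. Therefore
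\[
\theta(\GG)\le o(1)+Ce^{\eps n}e^{(C\eps-h)n}.
\]
Since $h>0$, the right-hand side tends to $0$ when $\eps$ is small. This is a contradiction, as $\theta\ne0$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\Gamma$ is automatic. Let $\cC$ and $\nu\ge\theta_\cC$ be given by Theorem~\ref{thm:key}, and let $a$ be as in Proposition~\ref{prop:singular}. Using the ergodic decomposition for $A$, write $\nu=\nu'+\nu''$, where $\nu'$ collects the components for which $a$ has zero entropy. Entropy is the integral of the entropies of the components, so $a$ has zero entropy for $\nu'$.

By Theorem~\ref{thm:EL}, the measure $\nu''$ is the sum of an absolutely continuous measure and a measure carried by $\mathcal V$. By Proposition~\ref{prop:singular}~i) and ii), the measure $\theta_\cC$ is singular with respect to $\nu''$. Hence $\theta_\cC\le\nu'$, which contradicts Proposition~\ref{prop:singular}~iii).
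\end{proof}

\subsection{Consequences}\label{subsec:consequences}

\begin{ex}\label{ex:H2H2}
Take a quaternion division algebra over $\QQ(\sqrt2)$ which splits at both real places. A torsion-free subgroup $\Gamma$ of finite index in the group of norm one elements of an order acts freely and cocompactly on $\HH^2\times\HH^2$, and it is an irreducible lattice. So $\Gamma$ is not automatic. It is quasi-isometric to a product of two closed hyperbolic surface groups, and that product is biautomatic.
\end{ex}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Parts i) and ii) follow from Example~\ref{ex:H2H2}. Part iii) holds because Helly groups are biautomatic \cite{CCGHO}.

For iv), pass to a finite cover whose fundamental group is a product $\Gamma_1\times\dots\times\Gamma_s$ of irreducible lattices with trivial center. Biautomaticity passes to subgroups of finite index, so in one direction we may assume that this product is biautomatic. Each $\Gamma_i$ is the centralizer of a finite generating set of the other factors, so it is biautomatic by \cite{GS}. By Theorem~\ref{thm:main} it has rank one. Conversely, cocompact lattices of rank one are hyperbolic, and products of hyperbolic groups are biautomatic \cite{ECHLPT}.
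\end{proof}

\begin{rem}
By \cite{Hae}, a cocompact lattice in $\mathrm{Sp}(2n,\RR)$ acts properly and cocompactly on an injective metric space, built from a polyhedral Finsler metric. For $n\ge2$, part iii) of the corollary shows that this space can never be replaced by a Helly graph, in contrast with the $p$-adic case.
\end{rem}

\begin{rem}
It is instructive to see where the proof stops for lattices which are automatic. In rank one, Theorem~\ref{thm:EL} fails, and the geodesic flow has many invariant measures of positive entropy. For a product of two surface groups it fails as well, and a divergent component may lie in a single factor. For lattices acting on Euclidean buildings, the function $\delta$ takes discrete values. The variance in Proposition~\ref{prop:random} can then vanish, and the strict inequality $h_\cC<2\rho(\lambda)$ is lost.
\end{rem}

Our argument uses irreducibility through measure rigidity, and synchronous fellow travelling through \eqref{eq:lip}. It leaves the following open.

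\begin{quest}
Can a reducible cocompact lattice with an irreducible factor of higher rank be automatic? Can an irreducible cocompact lattice of higher rank be asynchronously automatic?
\end{quest}

\begin{thebibliography}{ECHLPT92}

\bibitem[BQ16a]{BQclt}
Y.~Benoist and J.-F.~Quint. Central limit theorem for linear groups. \emph{Ann. Probab.} 44 (2016), 1308--1340.

\bibitem[BQ16b]{BQ}
Y.~Benoist and J.-F.~Quint. \emph{Random walks on reductive groups}. Springer, 2016.

\bibitem[BH99]{BH}
M.~Bridson and A.~Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem[CF10]{CF}
D.~Calegari and K.~Fujiwara. Combable functions, quasimorphisms, and the central limit theorem. \emph{Ergodic Theory Dynam. Systems} 30 (2010).

\bibitem[CCGHO25]{CCGHO}
J.~Chalopin, V.~Chepoi, A.~Genevois, H.~Hirai and D.~Osajda. Helly groups. \emph{Geom. Topol.} 29 (2025).

\bibitem[DOP00]{DOP}
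F.~Dal'bo, J.-P.~Otal and M.~Peign\'e. S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis. \emph{Israel J. Math.} 118 (2000).

\bibitem[EL15]{EL}
M.~Einsiedler and E.~Lindenstrauss. On measures invariant under tori on quotients of semisimple groups. \emph{Ann. of Math.} 181 (2015), 993--1031.

\bibitem[ECHLPT92]{ECHLPT}
D.~Epstein, J.~Cannon, D.~Holt, S.~Levy, M.~Paterson and W.~Thurston. \emph{Word processing in groups}. Jones and Bartlett, 1992.

\bibitem[EF97]{EF}
A.~Eskin and B.~Farb. Quasi-flats and rigidity in higher rank symmetric spaces. \emph{J. Amer. Math. Soc.} 10 (1997).

\bibitem[Far92]{Farb}
B.~Farb. Automatic groups: a guided tour. \emph{Enseign. Math.} 38 (1992).

\bibitem[GTT20]{GTT}
I.~Gekhtman, S.~Taylor and G.~Tiozzo. Counting problems in graph products and relatively hyperbolic groups. \emph{Israel J. Math.} 237 (2020).

\bibitem[GS91]{GS}
S.~Gersten and H.~Short. Rational subgroups of biautomatic groups. \emph{Ann. of Math.} 134 (1991), 125--158.

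\bibitem[GM89]{GM}
I.~Goldsheid and G.~Margulis. Lyapunov indices of a product of random matrices. \emph{Russian Math. Surveys} 44 (1989).

\bibitem[Hae22]{Hae}
T.~Haettel. Injective metrics on buildings and symmetric spaces. \emph{Bull. Lond. Math. Soc.} 54 (2022).

\bibitem[HSWW17]{HSWW}
T.~Haettel, A.-S.~Schilling, C.~Walsh and A.~Wienhard. Horofunction compactifications of symmetric spaces. arXiv:1705.05026.

\bibitem[HV24]{HV}
S.~Hughes and M.~Valiunas. Commensurating HNN-extensions: hierarchical hyperbolicity and biautomaticity. \emph{Comment. Math. Helv.} 99 (2024).

\bibitem[Kai89]{Kai}
V.~Kaimanovich. Lyapunov exponents, symmetric spaces, and a multiplicative ergodic theorem for semisimple Lie groups. \emph{J. Soviet Math.} 47 (1989).

\bibitem[KL18]{KL}
M.~Kapovich and B.~Leeb. Finsler bordifications of symmetric and certain locally symmetric spaces. \emph{Geom. Topol.} 22 (2018), 2533--2646.

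\bibitem[KlL97]{KlL}
B.~Kleiner and B.~Leeb. Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings. \emph{Publ. Math. IH\'ES} 86 (1997).

\bibitem[LM21]{LM}
I.~Leary and A.~Minasyan. Commensurating HNN extensions: nonpositive curvature and biautomaticity. \emph{Geom. Topol.} 25 (2021).

\bibitem[LY21]{LY}
E.~Leuzinger and R.~Young. Filling functions of arithmetic groups. \emph{Ann. of Math.} 193 (2021).

\bibitem[Mar91]{Mar}
G.~Margulis. \emph{Discrete subgroups of semisimple Lie groups}. Springer, 1991.

\bibitem[MS23]{MS}
I.~Morris and C.~Sert. A converse statement to Hutchinson's theorem and a dimension gap for self-affine measures. \emph{J. Eur. Math. Soc.} 25 (2023).

\bibitem[Mos55]{Mos}
G.~D.~Mostow. Self-adjoint groups. \emph{Ann. of Math.} 62 (1955), 44--55.

\bibitem[Par64]{Par}
W.~Parry. Intrinsic Markov chains. \emph{Trans. Amer. Math. Soc.} 112 (1964), 55--66.

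\bibitem[\'Swi06]{Swi}
J.~\'Swi\k{a}tkowski. Regular path systems and (bi)automatic groups. \emph{Geom. Dedicata} 118 (2006).

\end{thebibliography}

\end{document}
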